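\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\scope}{\mathrm{scope}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\drop}{\mathrm{drop}}
\newcommand{\Isolate}{\textnormal{\textsc{Isolate}}}
\newcommand{\Release}{\textnormal{\textsc{Release}}}
\newcommand{\Shrink}{\textnormal{\textsc{Shrink}}}
\newcommand{\Rebuild}{\textnormal{\textsc{Rebuild}}}

\title{Dynamic Approximation Schemes for Planar and Minor-Free Graphs\\ with Polylogarithmic Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

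\begin{document}
\maketitle

\begin{abstract}
Baker's technique gives approximation schemes for many weighted problems on planar graphs. The best fully dynamic counterpart we know of is due to Korhonen, Nadara, Pilipczuk, and Soko{\l}owski. It needs $n^{o(1)}$ time per update, this bound is \emph{amortized}, and the graph must exclude an apex graph as a minor.

We make the update time polylogarithmic and \emph{worst-case}, and we allow any excluded minor. For every fixed $\eps>0$ we obtain the following deterministic algorithms.
\begin{enumerate}
\item We maintain a $(1-\eps)$-approximate maximum weight independent set in $O(\log^4 n)$ worst-case time per edge or weight update. The same holds for weighted maximum cut and weighted Max-2CSP.
\item We maintain a $(1+\eps)$-approximate minimum weight dominating set in graphs of bounded degree in $O(\log^4 n)$ worst-case time. For fixed weights and arbitrary degrees, we maintain a $(1+\eps)$-approximate minimum weight vertex cover in $O(\log^7 n)$ worst-case time.
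\end{enumerate}
The proof follows the two-step deamortization approach of Bernstein, Forster, and Henzinger. (1)~We design an algorithm in which each individual update is cheap in expectation. It uses $O(\log n)$ levels, each of which pays only for the vertices in its own range of weight ranks, so that the total error is $O(\eps)$ and not $O(\eps\log n)$. (2)~We run buffered copies of this algorithm and answer queries from one that is up to date. The only random choice in the first step is the offset of a clock, which lets us derandomize the second step.
\end{abstract}

\section{Introduction}

A \emph{dynamic approximation scheme} maintains a solution within a factor of $1\pm\eps$ of the optimum while the input graph undergoes edge insertions, edge deletions, and weight changes. For NP-hard problems such as maximum weight independent set, the natural setting is that of planar graphs and, more generally, graphs that exclude a fixed minor. The static schemes for these classes go back to Baker~\cite{Baker94}. One discards an $\eps$ fraction of the weight so that the remaining graph has bounded treewidth, and solves the rest by dynamic programming.

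Without weights, the dynamic independent set problem is easy on these classes. The optimum is $\Omega(n)$ and one update changes it by at most one, so it suffices to recompute after every $\Theta(\eps n)$ updates, as in~\cite{GuptaP13}. With weights this fails, because one edge between two heavy vertices can change the optimum by a constant factor. Korhonen, Nadara, Pilipczuk, and Soko{\l}owski~\cite{KNPS24} gave the first dynamic version of Baker's technique. On graphs excluding a fixed apex graph as a minor, they approximate the maximum weight of an independent set in amortized update time $f(\eps)\cdot n^{o(1)}$, where $f$ is doubly exponential in a polynomial of $1/\eps$. They obtain the same bound for minimum weight dominating set when the degree is bounded. To our knowledge, no polylogarithmic bound was known, even for planar graphs and with amortization. Dynamic programming on graphs of bounded treewidth can now be maintained in logarithmic amortized time~\cite{Korhonen25}, but this does not say which vertices to discard as the graph changes.

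In this paper we give dynamic approximation schemes with deterministic polylogarithmic \emph{worst-case} update time for every class that excludes a minor.

We use the deamortization approach of Bernstein, Forster, and Henzinger~\cite{BFH21}. They say that an algorithm has \emph{worst-case expected} update time $\alpha$ if each individual update takes expected time at most $\alpha$. They show that $\Theta(\log n)$ independent copies of such an algorithm, each working through a buffer of updates at a fixed rate, give update time $O(\alpha\log^2 n)$ with high probability. It therefore suffices to find an algorithm whose expensive moments the update sequence cannot aim at. In our algorithm these moments are determined by a clock alone.

\paragraph{Details of the Main Theorem.}
All our results follow from one data structure. Let $\Sigma$ be a fixed finite set of \emph{states}. An \emph{instance} consists of
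\begin{itemize}
\item a simple graph $G=(V,E)$ on a fixed set of $n\ge2$ vertices,
\item a \emph{table} $\phi_v\colon\Sigma\to\mathbb R$ for each vertex and a table $\phi_{uv}\colon\Sigma^2\to\mathbb R$ for each edge, and
\item a \emph{default state} in $\Sigma$ and a \emph{price} $c(v)\ge0$ for each vertex $v$.
\end{itemize}
The value of an assignment $x\in\Sigma^V$ is $\sum_v\phi_v(x_v)+\sum_{uv\in E}\phi_{uv}(x_u,x_v)$. For $X\subseteq V$, let $\OPT(X)$ be the largest value of an assignment that gives each vertex of $X$ its default state. We say that the vertices of $X$ are \emph{pinned}, and we write $c(X)=\sum_{v\in X}c(v)$. An \emph{update} inserts an edge with its table, deletes an edge, or changes one table, default state, or price.

Table entries and prices are added, subtracted, and compared at unit cost. To express hard constraints we also allow the entry $-\infty$. Formally, entries are then lexicographically ordered pairs in $\mathbb Z\times\mathbb R$, and $-\infty$ stands for $(-1,0)$, so subtraction remains possible.

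\begin{theorem}\label{thm:main}
Fix $h\ge4$, $\Sigma$, and $0<\eps\le1$. There is a deterministic data structure that is initialized with an instance in $O(n\log n)$ time and, as long as $G$ has no $K_h$ minor, has the following properties:
\begin{enumerate}
\item Each update takes $O(\log^4 n)$ time in the worst case.
\item After each update it holds a set $X\subseteq V$ with $c(X)\le\eps\,c(V)$, together with the value $\OPT(X)$. It also represents an assignment attaining $\OPT(X)$, in which the state of any given vertex can be found in $O(\log n)$ time.
\end{enumerate}
For fixed $h$ and $\Sigma$, the hidden factors are at most $2^{2^{O(1/\eps^2)}}$.
\end{theorem}

\begin{remark}
As in~\cite{BFH21}, the data structure consists of several copies and a pointer to one that is up to date. Solutions are read through queries, and the solutions before and after an update may differ in many vertices. This is what ``maintain'' means in the theorems below. A single copy has amortized update time $O(\log^3 n)$.
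\end{remark}

\paragraph{First Result: Maximization Problems.}
If pinning a set $X$ loses at most $c(X)$, and $c(V)$ is within a constant factor of the optimum, then Theorem~\ref{thm:main} is an approximation scheme.

\begin{theorem}\label{thm:max}
Fix $h$ and $\eps>0$. In a fully dynamic $K_h$-minor-free graph with nonnegative weights, a $(1-\eps)$-approximate maximum weight independent set can be maintained deterministically in $O(\log^4 n)$ worst-case time per edge or weight update. The same holds for weighted Max-2CSP over a fixed domain, and in particular for weighted maximum cut.
\end{theorem}

Compared with~\cite{KNPS24}, the update time drops from $n^{o(1)}$ to polylogarithmic, amortization is removed, and the excluded minor is arbitrary. The dependence on $\eps$ remains doubly exponential.

\paragraph{Second Result: Minimization Problems.}
Here the optimum can be far smaller than the total weight, so the prices need more care. The first theorem below improves the dominating set result of~\cite{KNPS24} in the same three ways. The second needs no bound on the degree.

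\begin{theorem}\label{thm:ds}
Fix $h$, $D$, and $\eps>0$. In a fully dynamic $K_h$-minor-free graph of maximum degree at most $D$ with nonnegative weights, a $(1+\eps)$-approximate minimum weight dominating set can be maintained deterministically in $O(\log^4 n)$ worst-case time per edge or weight update.
\end{theorem}

\begin{theorem}\label{thm:vc}
Fix $h$ and $\eps>0$. In a fully dynamic $K_h$-minor-free graph with fixed nonnegative vertex weights, a $(1+\eps)$-approximate minimum weight vertex cover can be maintained deterministically in $O(\log^7 n)$ worst-case time per edge update.
\end{theorem}

\paragraph{Discussion of Our Contribution.}
The plan of summarizing untouched parts of the graph by tables, and passing a smaller instance to a next level, is that of~\cite{KNPS24}. The new ingredient is a shrinking step (Lemma~\ref{lem:shrink}) that can be repeated $\Theta(\log n)$ times without accumulating error and without enlarging the tables. Its price is that the decomposition depends on the weights. We must therefore be able to unpin a vertex that suddenly becomes heavy, which shapes the data structure of Section~\ref{sec:dynamic}.

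Several tools come from earlier work. Cutting a graph of bounded treewidth into parts with few neighbors in a given set is the argument behind protrusion decompositions~\cite{KimLPRRSS16}; for a dynamic use of these see~\cite{BertramHJK25}. Keeping the damage of an update additive over a periodically rebuilt hierarchy is also the principle of the connectivity algorithm of Meierhans and Probst Gutenberg~\cite{MeierhansP26}. The buffers and the counter in Section~\ref{sec:reduction} are from~\cite{BFH21}. Kiss~\cite{Kiss22} gave a related deterministic scheduling of copies for dynamic matching, and our choice of offsets is the one Chan~\cite{Chan98} used to shift quadtrees.

Section~\ref{sec:reduction} contains the deamortization and Section~\ref{sec:static} the shrinking step. Section~\ref{sec:dynamic} proves Theorem~\ref{thm:main}, and Section~\ref{sec:applications} derives the other three theorems.

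\section{Converting Periodic Rebuilding to Deterministic Worst-Case}\label{sec:reduction}

Fix an integer $\Lambda\ge0$, and let $\nu(m)$ be the largest $i\le\Lambda$ such that $2^i$ divides $m$. We call an algorithm \emph{$(\alpha,\Lambda)$-periodic} if it can be started with any \emph{offset} $\sigma\in\{0,\dots,2^\Lambda-1\}$, is correct for every offset, and spends at most $\alpha\,2^{\nu(t+\sigma)}$ steps on the $t$-th update.

With $\sigma=0$ its amortized update time is at most $\alpha(\Lambda+1)$. With a uniformly random $\sigma$ we have $\Pr[\nu(t+\sigma)\ge i]=2^{-i}$, so $\alpha(\Lambda+1)$ also bounds its worst-case expected update time. The reduction of~\cite{BFH21} then applies. We show that its independent random choices can be replaced by fixed offsets, which also saves a logarithmic factor.

\begin{theorem}\label{thm:reduction}
Every deterministic $(\alpha,\Lambda)$-periodic algorithm can be turned into a deterministic algorithm with worst-case update time $O(\alpha(\Lambda+1)^2)$. The new algorithm runs at most $\Lambda+3$ copies, and after each update it points to a copy that has processed all updates so far.
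\end{theorem}

\begin{proof}
Let $Q\in\{\Lambda+2,\Lambda+3\}$ be odd. For $0\le a<Q$, copy $a$ uses the offset $\sigma_a=\lfloor a2^\Lambda/Q\rfloor$. Each update is appended to the buffer of every copy. Each copy then works on its buffer, in order, for $\rho=\alpha(\Lambda+1+2Q)$ steps. The time per update is $O(Q\rho)$, and it remains to show that some buffer is empty afterwards.

The work left in a copy with offset $\sigma$ is at most the counter given by $C_0=0$ and
\[
C_t=\max\{C_{t-1}+\alpha\,2^{\nu(t+\sigma)}-\rho,\ 0\}.
\]
Suppose that $C_t>0$, and let $W\ge1$ be smallest with $C_{t-W}=0$. Then the increments of the last $W$ updates sum to more than $\rho W$. Let $i$ be the largest value of $\nu$ among these updates. At most $W/2^m+1$ of them have $\nu=m$, so
\[
(\Lambda+1+2Q)\,W<\sum_{m=0}^{i}(W+2^m)\le(\Lambda+1)W+2^{i+1}.
\]
Hence $W<2^i/Q$. For one of these $W$ updates, the clock $t'+\sigma$ was divisible by $2^i$, and therefore
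\[
(t+\sigma)\bmod 2^i\le W-1<2^i/Q-1 .
\]
We say that the copy is \emph{late at scale $i$}.

Suppose that two copies $a\ne a'$ are late at the same scale $i$ at time $t$. Then $\sigma_a-\sigma_{a'}$ has distance less than $2^i/Q-1$ from a multiple of $2^i$. Undoing the rounding changes this difference by less than one. After dividing by $2^i$, we find that $(a-a')2^{\Lambda-i}/Q$ has distance less than $1/Q$ from an integer, so it is an integer. This is impossible because $Q$ is odd and $0<|a-a'|<Q$. There are $\Lambda+1<Q$ scales, so some copy has $C_t=0$.
\end{proof}

\section{Shrinking a Minor-Free Instance}\label{sec:static}

From now on $r=h-1$. Let $\kappa\ge1$ be an integer, depending only on $h$, such that every simple $K_h$-minor-free graph with $N$ vertices has at most $\kappa N$ edges~\cite{Mader67}. Such a graph is $2\kappa$-degenerate.

A \emph{factor graph} is a $K_h$-minor-free bipartite graph $B$ with a side $Z$ of \emph{variables} and a side of \emph{factors}, in which every factor has degree at most $r$. A factor stands for a table on its neighbors. Variables have prices and can be pinned. Factors cannot be discarded, since one factor may summarize a large part of the original graph.

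\subsection{High-Level Overview}

We want to keep a small set $Y$ of variables and pin a cheap set $X$, so that $B-Y-X$ has components of constant size. Each component can then be replaced by one table on its neighbors in $Y$. This step will be repeated $\Theta(\log n)$ times, which raises two problems.

The first problem is the error. If every step lost an $\eps$ fraction of the total price, we would have to use $\eps/\log n$ in place of $\eps$, and the tables would become too large. We therefore put the $y$ most expensive variables into $Y$. A step then pays only for variables whose rank, in the order of prices, lies between $y$ and $|Z|$. These ranges barely overlap for different steps.

The second problem is the size of the new tables. The treewidth obtainable by pinning grows with the degree of the factors, and the degree of the new factors would grow with the treewidth. We break this cycle by pinning $O(y)$ further variables, after which every component has fewer than $h$ neighbors in $Y$. If $a_1\ge a_2\ge\dots$ are the prices, this costs $O(y\,a_y)$, with a large constant. However, the products $y\,a_y$, taken over the powers of two $y$, sum to at most twice the total price. So among sufficiently many consecutive powers of two, there is one for which the cost is negligible.

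\subsection{Tools}

We use two known theorems. The first is needed only in the analysis. For planar graphs it is Baker's layering, and without the linear bound it is due to DeVos et al.~\cite{DeVosDOSRSV04}.

\begin{theorem}[\cite{DemaineHK05}]\label{thm:dhk}
For every $h$ there is a constant $c_h$ such that, for every $k\ge2$, the vertices of a $K_h$-minor-free graph can be partitioned into $k$ sets so that deleting any one set leaves treewidth at most $c_hk$.
\end{theorem}

\begin{theorem}[\cite{AlonST90,LiptonT80}]\label{thm:separator}
In a $K_h$-minor-free graph with $N$ vertices one can find, in polynomial time, at most $\delta N$ vertices whose deletion leaves components of size $O_h(\delta^{-2})$.
\end{theorem}

The next lemma makes this linear in time when the degree is bounded. It uses the star contractions of Czygrinow, Ha\'n\'ckowiak, and Wawrzyniak~\cite{CzygrinowHW08}.

\begin{lemma}\label{lem:small}
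If the maximum degree is at most $\Delta\ge2$ and $\delta\le1/2$, then a set as in Theorem~\ref{thm:separator} can be found in time $\Delta^{(1/\delta)^{O_h(1)}}\cdot N$.
\end{lemma}

\begin{proof}
We maintain a partition into connected clusters, starting from singletons. In the graph of clusters, weight each edge by the number of original edges it represents, and let $M$ be the total weight. This graph is a minor of the input, so it has an orientation of out-degree at most $2\kappa$.

In one round, each non-isolated cluster selects its heaviest incident edge, with ties broken by a fixed order. By the orientation, the weights selected by the clusters sum to at least $M/(2\kappa)$. The selected edges form a forest, and each is selected at most twice, so the forest has weight at least $M/(4\kappa)$. Root it and split its edges by the parity of their depth. Both classes consist of disjoint stars, and we contract the heavier class. This multiplies $M$ by at most $1-1/(8\kappa)$, and it turns a bound $D$ on the diameter of the clusters into $3D+2$. A round takes linear time using radix sort.

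After $O_h(\log(1/\delta))$ rounds we have $M\le\delta N/2$ and diameter $(1/\delta)^{O_h(1)}$. So the clusters have size $\Delta^{(1/\delta)^{O_h(1)}}$. Delete one endpoint of each edge between clusters, and apply Theorem~\ref{thm:separator} with $\delta/2$ inside each cluster.
\end{proof}

Call two variables \emph{related} if they have a common factor, and let $d=\kappa r^2$.

\begin{lemma}\label{lem:order}
The variables of a factor graph can be ordered so that each is related to at most $d$ earlier ones. In particular, the factors have at most $2^d|Z|$ distinct nonempty neighborhoods.
\end{lemma}

\begin{proof}
Number the neighbors of each factor arbitrarily. For fixed $i<j$, the graph on $Z$ that joins the $i$-th and $j$-th neighbor of every factor is a minor of $B$. Thus any set $Z'\subseteq Z$ contains at most $\binom r2\kappa|Z'|$ related pairs, so the graph of related pairs is $d$-degenerate. A nonempty neighborhood is determined by its last variable $v$ and a subset of the earlier variables related to $v$.
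\end{proof}

We now strengthen Theorem~\ref{thm:dhk} so that only variables are deleted.

\begin{lemma}\label{lem:fragile}
For every $0<\eta\le1$ there is $\tau=O_h(1/\eta)$ such that every factor graph $B$ has a set $X\subseteq Z$ with $c(X)\le\eta\,c(Z)$ for which $B-X$ has a tree decomposition with bags of size at most $\tau$.
\end{lemma}

\begin{proof}
Order the variables by Lemma~\ref{lem:order}. A \emph{prefix} is a nonempty initial segment of the neighborhood of some factor. For each distinct prefix $S$, fix one factor $F_S$ adjacent to all of $S$. Each variable is the last element of at most $2^d$ prefixes.

Apply Theorem~\ref{thm:dhk} to $B$ with $k=\lceil(2^d+1)/\eta\rceil$, and let $U_1,\dots,U_k$ be the parts. Let $X_i$ consist of the variables in $U_i$ and the last elements of all prefixes $S$ with $F_S\in U_i$. Each variable lies in at most $2^d+1$ of these sets, so $c(X_i)\le\eta\,c(Z)$ for some $i$.

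Take a tree decomposition of $B-U_i$ of width at most $c_hk$. In every bag, replace each factor by its neighbors and then remove $X_i$. The bags now have size at most $r(c_hk+1)$. For a variable $v\notin X_i$, the bags containing $v$ are those that contained $v$ or a factor adjacent to $v$, and they still form a subtree.

Let $F$ be any factor with $N(F)\not\subseteq X_i$. Let $v$ be the last element of $N(F)\setminus X_i$, and let $S$ be the prefix of $N(F)$ ending in $v$. Since $v\notin X_i$, we have $F_S\notin U_i$. So some bag contains $S\setminus X_i=N(F)\setminus X_i$. Thus for every factor $F$ we can attach a new leaf bag $\{F\}\cup(N(F)\setminus X_i)$. This gives a tree decomposition of $B-X_i$.
\end{proof}

\begin{lemma}\label{lem:attach}
Let $B$ be a factor graph and let $Y,X\subseteq Z$ be disjoint. Suppose that $B-Y-X$ has a tree decomposition with bags of size at most $\tau$. Then there is a set $X'\subseteq Z\setminus Y$ with $|X'|\le r\tau\kappa|Y|$ such that every component of $B-Y-X-X'$ has at most $r$ neighbors in $Y$.
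\end{lemma}

\begin{proof}
Call a connected subgraph of $B-Y-X$ \emph{wide} if it has at least $h$ neighbors in $Y$. Take any family of disjoint wide subgraphs, and contract each to a single vertex. Process these vertices one at a time. The neighbors of the current one in $Y$ are not pairwise adjacent, since there is no $K_h$ minor. So we can contract it into one of them and create a new edge inside $Y$. The result is a minor on $Y$, so the family has at most $\kappa|Y|$ members.

The bags that meet a wide subgraph form a subtree, and disjoint subtrees belong to disjoint subgraphs. For subtrees of a tree, the least number of nodes meeting all of them equals the largest number of disjoint ones. Hence the union $H$ of at most $\kappa|Y|$ bags meets every wide subgraph.

Let $X'$ consist of the variables in $H$ and the neighbors outside $Y$ of the factors in $H$. In $B-Y-X-X'$, a factor of $H$ is isolated and has at most $r$ neighbors in $Y$. Every other component avoids $H$, so it is not wide.
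\end{proof}

\subsection{The Shrinking Step}

\begin{lemma}\label{lem:shrink}
For every $h\ge4$ and $0<\eps\le1$ there are integers $b,\Delta,s\le2^{O_h(1/\eps^2)}$, where $b\ge8$ is a power of two, with the following property. Let $z\ge1$ be an integer, and let $B$ be a factor graph with $|Z|\le b^2z$ whose factors have distinct neighborhoods. Let $a_1\ge a_2\ge\dots$ be the prices of its variables, padded with zeros. Then in $O_{h,\eps}(z)$ time we can compute disjoint sets $Y,X\subseteq Z$ such that
\begin{enumerate}
\item[(S1)] $|Y|\le bz/2$;
\item[(S2)] every variable outside $Y$ has degree at most $\Delta$;
\item[(S3)] every component of $B-Y-X$ has at most $s$ nodes and at most $r$ neighbors in $Y$;
\item[(S4)] $c(X)\le\eps\sum_{i=z+1}^{b^2z}a_i$.
\end{enumerate}
Moreover, if $|Z|\le b^2$, then (S2) and (S3) already hold for $Y=X=\emptyset$.
\end{lemma}

\begin{proof}
Let $\tau$ be given by Lemma~\ref{lem:fragile} for $\eta=\eps/2$. It is essential that $\tau$ is fixed first. We set
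\[
P=\lceil12r\tau\kappa/\eps\rceil,\qquad b=2^{P+2},\qquad \Delta=r2^db^2,\qquad \delta=\frac1{(2^d+2)b^2}.
\]
Let $s$ be the larger of $1/\delta$ and the component size in Lemma~\ref{lem:small}. By Lemma~\ref{lem:order}, $B$ has at most $z/\delta$ nodes and at most $\Delta z$ edges. For $z=1$ this proves the last sentence of the lemma. Write $A=\sum_{i>z}a_i$ for the sum in (S4).

\emph{Choosing $Y$.} For each $y\in\{2z,4z,\dots,2^Pz\}$ we have $\frac y2\,a_y\le\sum_{y/2<i\le y}a_i$. These $P$ ranges of indices are disjoint and lie above $z$. So the candidate $y$ that minimizes $y\,a_y$ satisfies
\begin{equation}\label{eq:cut}
y\,a_y\le 2A/P .
\end{equation}
Let $Y$ consist of the $y$ most expensive variables (all of them if $|Z|<y$) and all variables of degree more than $\Delta$. There are at most $z$ of the latter, so $|Y|\le2y\le bz/2$. This gives (S1) and (S2). Every variable outside $Y$ has price at most $a_y$, and $c(Z\setminus Y)\le A$.

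\emph{Choosing $X$.} The graph $B-Y$ has maximum degree at most $\Delta$. Lemma~\ref{lem:small} finds at most $z$ nodes whose deletion leaves components of size at most $s$. Replace each factor among these nodes by its neighbors outside $Y$. This gives a set $X_1$ of at most $rz$ variables such that the components of $B-Y-X_1$ have size at most $s$.

In each of these components, find by exhaustive search a cheapest set of variables whose deletion leaves only components with at most $r$ neighbors in $Y$. Let $X_2$ be the union of these sets, and let $X=X_1\cup X_2$. Then (S3) holds. With linear-time selection for the values $a_y$, all steps take $O_{h,\eps}(z)$ time.

\emph{Bounding the price.} Apply Lemma~\ref{lem:fragile} to $B-Y$. We get a set $X_3$ with $c(X_3)\le\eps A/2$ such that $B-Y-X_3$ has a tree decomposition with bags of size at most $\tau$. Lemma~\ref{lem:attach} then gives a set $X_4$ of at most $2r\tau\kappa y$ variables outside $Y$, such that all components of $B-Y-X_3-X_4$ have at most $r$ neighbors in $Y$. The restriction of $X_3\cup X_4$ to a component of $B-Y-X_1$ is a feasible choice in the exhaustive search. Hence $c(X_2)\le c(X_3)+c(X_4)$, and by~\eqref{eq:cut},
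\[
c(X)\le\frac{\eps A}2+(rz+2r\tau\kappa y)\,a_y\le\frac{\eps A}2+3r\tau\kappa\cdot\frac{2A}P\le\eps A. \qedhere
\]
\end{proof}

\section{Dynamic Approximation with Worst-Case Update Time}\label{sec:dynamic}

In this section we give an $(O(\log^2 n),O(\log n))$-periodic algorithm and prove Theorem~\ref{thm:main}. Let $b,\Delta,s$ be the constants of Lemma~\ref{lem:shrink} for $\eps/3$. Let $L\ge1$ be the smallest positive integer with $b^{L+2}\ge n$. Factors depending on $h$, $\Sigma$, and $\eps$ are treated as constants.

\subsection{Setup of the Algorithm}

We maintain disjoint sets $X_1,\dots,X_L\subseteq V$, whose union $X$ is the set of pinned vertices; we put $X_0=\emptyset$. We also maintain a rooted forest. Each node $F$ has a \emph{level}, a set $\scope(F)$ of at most $r$ vertices, and a table on $\Sigma^{\scope(F)}$. There are three kinds of nodes.
\begin{itemize}
\item A \emph{leaf} is a vertex table or an edge table of the instance. Its scope is the vertex or the two endpoints, and its level is $L+1$.
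\item A \emph{bundle} of level $j\le L$ has one or more children, all of level greater than $j$ and all with the same scope. The bundle has this scope too, and its table is the sum of their tables.
\item A \emph{block} $F$ of level $j\le L$ has between one and $s$ children, all of them bundles of level $j$. The union of their scopes is partitioned into $\scope(F)$, a set $\own(F)$ of at most $s$ vertices that $F$ \emph{owns}, and a set $\drop(F)$ of vertices that $F$ \emph{drops}. To get the table of $F$, we add the tables of the children, give the dropped vertices their default states, and maximize over the states of the owned vertices. A maximizer is stored with each entry.
\end{itemize}
Levels are nonnegative, so every node has at most $2L+2$ proper ancestors. We keep linked lists of the roots, of the nodes of each level, and of each $X_j$. Each vertex has a list of the blocks that own or drop it. The leaf of an edge is found in a balanced search tree.

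\paragraph{Invariants.}
\begin{itemize}
\item \textbf{Invariant 1:} A block of level $j$ drops only vertices of $X_j\cup\dots\cup X_L$. Each vertex is dropped by at most $\Delta$ blocks of each level. No pinned vertex is owned.
\item \textbf{Invariant 2:} Each vertex $v$ is owned by at most one block. If $F$ owns $v$, then all leaves with $v$ in their scope are descendants of $F$.
\item \textbf{Invariant 3:} For each block $F$, the bipartite graph that joins each child to the vertices of $\own(F)$ in its scope is connected.
\end{itemize}
A pinned vertex may be dropped by some blocks and still occur in the scopes of others. This matters for vertices that become expensive. Updates can expose more and more tables that mention a pinned vertex. If we always dropped it from them at once, unpinning it could take a long time. Instead, it stays in the scopes until it reaches a level at which its degree is small.

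\paragraph{Subroutines.}
An \emph{elementary step} is one of the following two operations. The first deletes a block that is a root, so that its children become roots. The second cuts one child from a bundle that is a root and subtracts its table; the bundle is deleted if it has no child left. Both take constant time.

\begin{itemize}
\item $\Isolate(F)$ makes $F$ a root. If $F$ has a parent $F'$, it first calls $\Isolate(F')$. It then deletes $F'$ if $F'$ is a block, and cuts $F$ from $F'$ if $F'$ is a bundle.

\item $\Release(v)$ isolates and deletes every block that owns or drops $v$. It then removes $v$ from $X$ if $v$ is pinned.

\item $\Shrink(j)$ is called when all nodes have level greater than $j$. It creates level $j$ as follows.
\begin{enumerate}
\item Group the roots by scope, and make each group the children of a new bundle. Let $Z$ be the union of the scopes. Let $B$ be the bipartite graph that joins each new bundle to the vertices of its scope.
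\item If $j\ge1$, apply Lemma~\ref{lem:shrink} to $B$ with $z=b^j$, and call the resulting sets $Y$ and $X'$. If $j=0$, let $Y=X'=\emptyset$.
\item Pin the vertices of $X'$ that are not yet pinned by putting them into $X_j$. Let $K=(X\cap Z)\setminus Y$, where $X$ now includes $X_j$.
\item Create one block for each component of $B-Y-K$. Its children are the bundles of the component, and it owns the vertices of the component. It drops the neighbors of the component in $K$. Its scope consists of the neighbors in $Y$.
\end{enumerate}

\item $\Rebuild(j)$ deletes all nodes of level at most $j$ and empties $X_1,\dots,X_j$. It then calls $\Shrink(j),\Shrink(j-1),\dots,\Shrink(0)$.
\end{itemize}

\paragraph{Handling Updates.}
We initialize by creating the leaves and calling $\Rebuild(L)$. By Invariants~1 and~2, $\Release$ deletes at most $\Delta(L+1)$ blocks that own or drop its argument. So two calls to $\Release$ and one call to $\Isolate$ perform at most $m=(2\Delta(L+1)+1)(2L+3)$ elementary steps. Let $g=O(L^2)$ be the smallest power of two with $g\ge r(sm+1)$. Level $j$ has the \emph{period}
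\[
p_j=\max\{1,\ b^j/(2g)\}.
\]
The periods are nondecreasing powers of two, and $p_0=1$. Given the offset $\sigma$, the $t$-th update is processed as follows.
\begin{enumerate}
\item Call $\Release$ on the vertex, or on both endpoints of the edge, that the update concerns.
\item If the update changes or deletes a table, call $\Isolate$ on its leaf.
\item Apply the update. A new edge becomes a new leaf, which is a root.
\item Call $\Rebuild(j)$ for the largest $j\le L$ such that $p_j$ divides $t+\sigma$.
\end{enumerate}

\subsection{Correctness of the Algorithm}

We prove the invariants and the preconditions of Lemma~\ref{lem:shrink} together, by induction over the operations of the algorithm. In Lemmas~\ref{lem:minor} to~\ref{lem:invariants} we thus assume that all three statements hold for earlier operations.

\begin{observation}\label{obs:scope}
An owned vertex is in the scope of no root. A vertex that is neither owned nor pinned is in the scope of every ancestor of every leaf that has it in its scope.
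\end{observation}

\begin{proof}
A vertex in the scope of an inner node is in the scope of some child. So if $v$ is in the scope of a root, it is in every scope along a path to a leaf. By Invariant~2 this path would pass through the owner of $v$, whose scope does not contain $v$. For the second claim, a vertex disappears from the scope on the way up only at a block that owns or drops it, and dropped vertices are pinned.
\end{proof}

\begin{lemma}\label{lem:minor}
In every call to $\Shrink$, the graph $B$ is $K_h$-minor-free.
\end{lemma}

\begin{proof}
Let $G^+$ be the bipartite graph that joins each leaf to the vertices of its scope. It arises from the current graph $G$ by subdividing edges and adding pendant vertices. Since $h\ge4$, it has no $K_h$ minor.

We assign to each node $F$ a connected subgraph $M(F)$ of $G^+$ that is adjacent to every vertex of $\scope(F)$. For a leaf, it is the leaf itself. For a bundle, it is the subgraph of any one child. For a block, it is induced by $\own(F)$ and the subgraphs of all children; this is connected by Invariant~3.

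The subgraph $M(F)$ consists of leaves in the subtree of $F$ and vertices owned in this subtree. So the subgraphs of the new bundles are pairwise disjoint, and by Observation~\ref{obs:scope} they avoid $Z$. Contracting them shows that $B$ is a minor of $G^+$.
\end{proof}

\begin{lemma}\label{lem:size}
At the start of every call to $\Shrink(j)$ there are $O(b^j)$ roots, and the union of their scopes has size at most $b^{j+2}$.
\end{lemma}

\begin{proof}
For $j=L$, the roots are the at most $(\kappa+1)n$ leaves, and $n\le b^{L+2}$. Let $j<L$. At any moment, let $R_j$ be the set of nodes that would be roots if all nodes of level at most $j$ were deleted. Let $Z_j$ be the union of their scopes.

Right after $\Shrink(j+1)$, the set $R_j$ consists of the blocks of level $j+1$. By Lemma~\ref{lem:order} there are at most $2^db^{j+3}+1$ of them, and by (S1) we have $|Z_j|\le b^{j+2}/2$.

Creating or deleting levels at most $j$ in a call to $\Rebuild$ does not change $R_j$. An elementary step adds at most $s$ nodes to $R_j$, and a new leaf adds one. So Steps~1 to~3 of an update increase each of $|R_j|$ and $|Z_j|$ by at most $g$. When $\Shrink(j)$ is called, at most $p_{j+1}-1$ updates have been applied since the last call to $\Shrink(j+1)$. The total increase is thus at most $g(p_{j+1}-1)\le b^{j+1}/2$.
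\end{proof}

These two lemmas show that Lemma~\ref{lem:shrink} applies whenever it is invoked. By its last sentence, (S2) and (S3) also hold in $\Shrink(0)$.

\begin{lemma}\label{lem:invariants}
All scopes and tables agree with their definitions, and Invariants~1 to~3 hold throughout.
\end{lemma}

\begin{proof}
An elementary step modifies only a root and leaves the subtree of every surviving block unchanged. So it preserves all claims. A vertex is unpinned by $\Release$, or has its default state changed, only when no block drops it. A leaf is changed or deleted only when it is a root. A new leaf is added only when its endpoints have no owner.

The nodes deleted by $\Rebuild(j)$ include all their ancestors. The remaining blocks have level greater than $j$, so by Invariant~1 they drop no vertex of $X_1\cup\dots\cup X_j$.

Now consider $\Shrink(j)$. Since $X'\subseteq K$, each component of $B-Y-K$ lies in a component of $B-Y-X'$. So (S3) gives the bounds on the scope, children, and owned vertices of a new block. Each component contains a bundle, because every vertex of $Z$ has a neighbor in $B$. Invariant~3 holds because a block is a component.

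The newly pinned vertices lie in $Z$, so they are not owned, by Observation~\ref{obs:scope}. The newly owned vertices lie outside $Y\cup K$, so they are not pinned. A vertex of $K$ lies in $X_j\cup\dots\cup X_L$, and by (S2) it is dropped by at most $\Delta$ new blocks. This proves Invariant~1.

Finally, a newly owned vertex $v$ was neither owned nor pinned before. By Observation~\ref{obs:scope}, every leaf with $v$ in its scope lies below a new bundle adjacent to $v$ in $B$. All these bundles become children of the owner of $v$. This proves Invariant~2.
\end{proof}

\begin{lemma}\label{lem:value}
After each update all roots have empty scope, and their tables sum to $\OPT(X)$. The state of a given vertex in a fixed assignment attaining this value can be found in $O(L)$ time.
\end{lemma}

\begin{proof}
Every update ends with $\Shrink(0)$, where $Y=\emptyset$. So all roots have empty scope. Call an assignment \emph{admissible} if it gives all pinned vertices their default states. We claim that for every node $F$ and every admissible $y$, the entry of $F$ at the restriction of $y$ to $\scope(F)$ equals the maximum sum of the leaves in the subtree of $F$, taken over all admissible assignments that agree with $y$ on $\scope(F)$.

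This is clear for leaves. Let $F$ be an inner node, and let $v$ be an unpinned vertex that occurs in a leaf below a child $F'$ but not in $\scope(F')$. Then $v$ is owned in the subtree of $F'$. By Invariant~2 it occurs below no other child, and it is in the scope of no child. Hence, once the states on the union of the children's scopes are fixed, the maximization splits into independent maximizations for the children.

For a bundle, these states are given by $y$. For a block, they are given by $y$ on $\scope(F)$, they are forced on $\drop(F)$, and they are free on $\own(F)$, by Invariant~1. In both cases the claim follows from the definition of the table. The same splitting applies to the set of all roots, so their tables sum to $\OPT(X)$.

Following the stored maximizers from the roots downwards defines an assignment attaining this value. A pinned vertex has its default state. Every other vertex has an owner, by Observation~\ref{obs:scope}, and its state is found by following the path from the root to that owner.
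\end{proof}

\subsection{Analysis of Error and Running Time}

The sets $X_j$ were computed at different times and for different prices. The next lemma compares all of them with the current prices.

\begin{lemma}\label{lem:error}
After each update we have $c(X)\le\eps\,c(V)$.
\end{lemma}

\begin{proof}
Let $\pi_1\ge\pi_2\ge\dots$ be the current prices of all vertices, padded with zeros. Fix $j\ge1$ and consider the last call to $\Shrink(j)$. Let $a_1\ge a_2\ge\dots$ be the prices of the vertices of its set $Z$ at that time.

Since then there have been at most $p_j-1\le b^j/2$ updates. Of the $i$ vertices that had price at least $a_i$, at least $i-b^j/2$ still have it. So $a_i\le\pi_{i-b^j/2}$ for $i>b^j/2$.

The set $X_j$ has only lost vertices since the call. A vertex is released before its price changes, so the remaining ones have their old prices. By (S4),
\[
c(X_j)\le\frac\eps3\sum_{b^j<i\le b^{j+2}}a_i\le\frac\eps3\sum_{b^j/2<i\le b^{j+2}}\pi_i .
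\]
An index $i$ occurs in the last sum only if $i/b^2\le b^j<2i$. This holds for at most three values of $j$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:time}
The algorithm is $(\alpha,\Lambda)$-periodic with $\alpha=O(\log^2 n)$ and $\Lambda=\log_2p_L=O(\log n)$. It is initialized in $O(n)$ time.
\end{lemma}

\begin{proof}
Steps~1 to~3 of an update take $O(g+\log n)$ time. In $\Shrink(j)$ we rename the vertices of $Z$ to $1,\dots,|Z|$ using a scratch array, and group the scopes by radix sort. Each new block has constant size, so its table is computed in constant time. By Lemmas~\ref{lem:size} and~\ref{lem:shrink}, the call takes $O(b^j)$ time. In particular it creates $O(b^j)$ nodes and edges of the forest, which bounds the time to delete level $j$ later.

Thus $\Rebuild(j)$ takes time $O(\sum_{i\le j}b^i)=O(b^j)=O(g\,p_j)$. At time $t$ it is called only if $p_j$ divides $t+\sigma$, and then $p_j\le2^{\nu(t+\sigma)}$. Initialization takes $O(n+b^L)=O(n)$ time; the search tree on the edges is built after radix sorting them.
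\end{proof}

\paragraph{Putting Everything Together.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:value} and~\ref{lem:error}, the algorithm has the second property for every offset. By Lemma~\ref{lem:time} and Theorem~\ref{thm:reduction}, $O(\log n)$ copies of it give worst-case update time $O(\log^2 n\cdot\log^2 n)$. They are initialized in $O(n\log n)$ time.

The hidden factors are polynomial in $b$, in $\Delta$, in the cost $\Delta^{b^{O_h(1)}}$ of Lemma~\ref{lem:small}, and in the cost $(2|\Sigma|)^{O(s)}$ of the exhaustive searches. For fixed $h$ and $\Sigma$, all of these are at most $2^{2^{O(1/\eps^2)}}$.
\end{proof}

\section{Dynamic Approximation Schemes}\label{sec:applications}

We may assume $h\ge4$ and $\eps\le1$. In this section $\OPT$ denotes the optimum of the problem at hand, and $w$ denotes the vertex weights. For minimization problems we speak of costs; the tables contain their negatives.

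\subsection{Maximization Problems}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
For independent set, let $\Sigma=\{0,1\}$ with default state $0$. Let $\phi_v(1)=w(v)$ and $\phi_{uv}(1,1)=-\infty$, let all other entries be zero, and let $c=w$. Then $\OPT(X)$ is the maximum weight of an independent set avoiding $X$, which is at least $\OPT-c(X)$. The graph is $(2\kappa+1)$-colorable, so $c(V)\le(2\kappa+1)\OPT$. Apply Theorem~\ref{thm:main} with $\eps/(2\kappa+1)$.

An instance of weighted Max-2CSP is an instance in our sense with nonnegative tables. Choose the default states arbitrarily, and let $c(v)$ be the sum of the largest entries of the tables that involve $v$. Resetting the vertices of $X$ in an optimal assignment loses at most $c(X)$. A uniformly random assignment shows that $c(V)\le2|\Sigma|^2\,\OPT$. Each update changes at most two prices. Apply Theorem~\ref{thm:main} with $\eps/(2|\Sigma|^2)$.
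\end{proof}

\subsection{Minimization Problems}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Each vertex has $D$ ports, and an inserted edge takes a free port at each endpoint. Let $\mu(v)$ be the smallest weight in the closed neighborhood $N[v]$. A vertex $v$ has the following states.
\begin{itemize}
\item It is \emph{chosen}, at cost $w(v)$.
\item It \emph{points} to one of its ports, at cost zero. The port must be in use, and the neighbor there must be chosen. These conditions are expressed by the vertex table and the edge table.
\item It is in the default state, at cost $\mu(v)$.
\end{itemize}
Given a feasible assignment, take the chosen vertices and a lightest vertex of $N[v]$ for each $v$ in the default state. This is a dominating set whose weight is at most the cost. Conversely, every dominating set gives an assignment whose cost is its weight.

Let $c(v)=\sum_{u\in N[v]}\mu(u)$. In an optimal assignment, move the vertices of $X$ and all vertices pointing to them to the default state. The assignment stays feasible, and its cost grows by at most $c(X)$. Each vertex $u$ is dominated in an optimal solution by a vertex of weight at least $\mu(u)$, so $\sum_u\mu(u)\le(D+1)\OPT$. Hence $c(V)\le(D+1)^2\,\OPT$. Each update changes $O(D^2)$ tables and prices. Apply Theorem~\ref{thm:main} with $\eps/(D+1)^2$.
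\end{proof}

For vertex cover we use the following result.

\begin{theorem}[\cite{ChekuriCHHQRS24}]\label{thm:orientation}
In a fully dynamic graph of bounded arboricity, an orientation of bounded out-degree can be maintained deterministically in $O(\log^3 n)$ worst-case time per update.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Maintain an orientation of out-degree at most $D=O_h(1)$ by Theorem~\ref{thm:orientation}. Let $w^-(v)$ be the total weight of the in-neighbors of $v$, and let $C^*$ be an optimal cover. All in-neighbors of a vertex outside $C^*$ lie in $C^*$, so
\begin{equation}\label{eq:in}
\sum_{v\notin C^*}w^-(v)\le D\cdot\OPT .
\end{equation}
Let $k=\lceil2D/\eps\rceil$. Sort the arcs into $v$ by increasing weight of their tails, breaking ties in a fixed way. The arcs of the longest prefix of total weight at most $k\,w(v)$ are \emph{paid}. A vertex is \emph{forced} if some arc into it is unpaid, that is, if $w^-(v)>k\,w(v)$. A vertex is \emph{active} if it is the tail of a paid arc.

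\emph{The instance.} The states are ``in'', at cost $w(v)$, and ``out'', at cost zero. Hard constraints require that all edges are covered and that all forced vertices are in. Let $C$ consist of $C^*$ and all forced vertices. By~\eqref{eq:in}, $w(C)\le(1+D/k)\OPT\le(1+\eps/2)\OPT$.

If $v$ is active or $w(v)\le w^-(v)$, its default state is ``in'' and its price is $w(v)$. This includes all forced vertices. Otherwise its default state is ``out'' and its price is $w^-(v)$.

\emph{The loss from pinning.} Let $v$ have default state ``out''. It is not forced, so its in-neighbors are active. It is not active, so its out-neighbors are forced. In particular, all its neighbors have default state ``in''. Now modify $C$ as follows. Add the vertices of $X$ with default state ``in''. For each vertex of $X$ with default state ``out'', remove it and add its in-neighbors. The result is a vertex cover that contains all forced vertices and respects $X$. Its weight is at most $w(C)+c(X)$.

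\emph{The total price.} The active vertices have total weight at most $\sum_v\min\{k\,w(v),w^-(v)\}$. Using the first term for $v\in C^*$ and~\eqref{eq:in} for the others, this is at most $(k+D)\OPT$. An inactive vertex has price $\min\{w(v),w^-(v)\}$, and in the same way these prices sum to at most $(1+D)\OPT$. So Theorem~\ref{thm:main} with $\eps/(2(k+2D+1))$ gives a cover of weight at most $(1+\eps)\OPT$.

\emph{The update time.} Consider the insertion of one arc into $v$. No old unpaid arc becomes paid. If the new arc precedes the last paid arc, then giving up that arc, which is at least as heavy, restores the budget. Otherwise all paid arcs remain paid. So at most one old arc changes its status. A deletion is the reverse of an insertion, so the same holds for it. We find these changes in $O(\log n)$ time with a balanced search tree, and they affect $O(1)$ tables, default states, and prices. An edge update reorients $O(\log^3 n)$ arcs, and each costs $O(\log^4 n)$ time.
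\end{proof}

\section{Conclusion}

We have shown that Baker's technique can be made fully dynamic with polylogarithmic worst-case update time on every class that excludes a minor. Tying the levels of the hierarchy to weight ranks keeps the error from accumulating. Tying all expensive work to a clock makes the approach of~\cite{BFH21} applicable, even deterministically.

Our results leave several cases open: weighted dominating set without a degree bound, vertex cover under weight changes, and the maintenance of one explicit solution that changes little per update. It would also be interesting to reduce the update time to $O(\log n)$, and the dependence on $1/\eps$ to a single exponential.

\begin{thebibliography}{DDO{$^+$}04}

\bibitem[AST90]{AlonST90}
N.~Alon, P.~Seymour, and R.~Thomas.
A separator theorem for graphs with an excluded minor and its applications.
In \emph{STOC}, 1990.

\bibitem[Bak94]{Baker94}
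B.~S. Baker.
Approximation algorithms for NP-complete problems on planar graphs.
\emph{Journal of the ACM}, 41(1), 1994.

\bibitem[BFH21]{BFH21}
A.~Bernstein, S.~Forster, and M.~Henzinger.
A deamortization approach for dynamic spanner and dynamic maximal matching.
\emph{ACM Transactions on Algorithms}, 17(4), 2021. arXiv:1810.10932.

\bibitem[BHJK25]{BertramHJK25}
C.~Bertram, D.~Haun, M.~V. Jensen, and T.~Korhonen.
Dynamic meta-kernelization.
arXiv:2511.03461, 2025.

\bibitem[CCH{$^+$}24]{ChekuriCHHQRS24}
C.~Chekuri, A.~B. Christiansen, J.~Holm, I.~van~der Hoog, K.~Quanrud, E.~Rotenberg, and C.~Schwiegelshohn.
Adaptive out-orientations with applications.
In \emph{SODA}, 2024.

\bibitem[Cha98]{Chan98}
T.~M. Chan.
Approximate nearest neighbor queries revisited.
\emph{Discrete \& Computational Geometry}, 20(3), 1998.

\bibitem[CHW08]{CzygrinowHW08}
A.~Czygrinow, M.~Ha\'n\'ckowiak, and W.~Wawrzyniak.
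Fast distributed approximations in planar graphs.
In \emph{DISC}, 2008.

\bibitem[DDO{$^+$}04]{DeVosDOSRSV04}
M.~DeVos, G.~Ding, B.~Oporowski, D.~P. Sanders, B.~Reed, P.~Seymour, and D.~Vertigan.
Excluding any graph as a minor allows a low tree-width 2-coloring.
\emph{Journal of Combinatorial Theory, Series B}, 91(1), 2004.

\bibitem[DHK05]{DemaineHK05}
E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi.
Algorithmic graph minor theory: Decomposition, approximation, and coloring.
In \emph{FOCS}, 2005.

\bibitem[GP13]{GuptaP13}
M.~Gupta and R.~Peng.
Fully dynamic $(1+\epsilon)$-approximate matchings.
In \emph{FOCS}, 2013.

\bibitem[Kis22]{Kiss22}
P.~Kiss.
Deterministic dynamic matching in worst-case update time.
In \emph{ITCS}, 2022.

\bibitem[KLP{$^+$}16]{KimLPRRSS16}
E.~J. Kim, A.~Langer, C.~Paul, F.~Reidl, P.~Rossmanith, I.~Sau, and S.~Sikdar.
Linear kernels and single-exponential algorithms via protrusion decompositions.
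\emph{ACM Transactions on Algorithms}, 12(2), 2016.

\bibitem[KNPS24]{KNPS24}
T.~Korhonen, W.~Nadara, M.~Pilipczuk, and M.~Soko{\l}owski.
Fully dynamic approximation schemes on planar and apex-minor-free graphs.
In \emph{SODA}, 2024.

\bibitem[Kor25]{Korhonen25}
T.~Korhonen.
Dynamic treewidth in logarithmic time.
In \emph{FOCS}, 2025. arXiv:2504.02790.

\bibitem[LT80]{LiptonT80}
R.~J. Lipton and R.~E. Tarjan.
Applications of a planar separator theorem.
\emph{SIAM Journal on Computing}, 9(3), 1980.

\bibitem[Mad67]{Mader67}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
\emph{Mathematische Annalen}, 174, 1967.

\bibitem[MP26]{MeierhansP26}
S.~Meierhans and M.~Probst Gutenberg.
Dynamic connectivity with expected polylogarithmic worst-case update time.
In \emph{SODA}, 2026. arXiv:2510.08297.

\end{thebibliography}

\end{document}
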